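\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\matr}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

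\title{Depth in the mod $p$ Local Langlands Correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mod $p$ Local Langlands Correspondence for $\GL_2(\Q_p)$, $p\geq 5$, preserves depth up to an absolute constant, on all representations of finite length. That is, the least level whose invariants generate a representation agrees, up to a bounded error, with the highest ramification break of the associated Galois representation. As a consequence, the optimal level at $p$ of a modular Galois representation with values in a finite $\F_p$-algebra is one of three consecutive integers determined by its ramification. We also show that, for all weights and slopes, the standard lattice in a two-dimensional crystalline representation satisfies a ramification bound independent of the weight, and never has ``tr\`es ramifi\'ee'' reduction.
\end{abstract}

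\maketitle

\section{Introduction}

Fix a prime $p\geq 5$. The mod $p$ Local Langlands Correspondence is one of the main tools for reducing two-dimensional crystalline representations of $\cG=G_{\Q_p}$. Bhattacharya, Ghate and Rozensztajn \cite{BGR} used it to find the semisimplified reduction in slope $1$. Further ranges of slopes are treated in \cite{Gha}, \cite{BGV}, \cite{GM}, and restrictions valid in all weights are given in \cite{LTXZ}, \cite{BGK}.

A semisimple mod $p$ representation of $\cG$ is tame, so semisimplification discards all the wild ramification. Much less is known about how this ramification appears on the automorphic side. The basic result is Colmez's criterion \cite[VII.4]{Col} for an extension of $1$ by the mod $p$ cyclotomic character $\omega$ to be ``peu'' or ``tr\`es ramifi\'ee'', which is applied in \cite[\S7]{BGR} by means of specially constructed lattices. Here we give an automorphic description of the size of the wild ramification for every representation of finite length.

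We need two invariants. Let $\cG^u$ be the ramification filtration in the upper numbering of \cite{Ser68}. The \emph{depth} of a finite $\cG$-module $V$ is
$$d(V)=\inf\{u>0 : \cG^u \text{ acts trivially on } V\}.$$
Let $G=\GL_2(\Q_p)$, $K=\GL_2(\Z_p)$ and $K_n=1+p^nM_2(\Z_p)$. Let $\F$ be a finite field of characteristic $p$, and let $\mathrm{Rep}_\F(G)$ be the category of smooth $\F[G]$-modules of finite length with a central character. Colmez's functor $\Pi\mapsto V(\Pi)$ takes this category to finite-dimensional representations of $\cG$ over $\F$. It kills the finite-dimensional $\Pi$. We therefore define the \emph{level} $n(\Pi)$ to be the least $n\geq 1$ such that $\Pi^{K_n}$ generates a subrepresentation of finite codimension.

\begin{theorem}\label{main}
Let $\Pi\in\mathrm{Rep}_\F(G)$ and let $n\geq 1$ be an integer. Put $c_p=4$ if $p=5$, $c_p=3$ if $7\leq p\leq 31$, and $c_p=2$ if $p\geq 37$.
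\begin{enumerate}
\item If $\cG^n$ acts trivially on $V(\Pi)$, then $n(\Pi)\leq n+1$.
\item If $n(\Pi)\leq n$, then $\cG^{n+c_p}$ acts trivially on $V(\Pi)$.
\end{enumerate}
In particular,
$$n(\Pi)-2\ \leq\ d(V(\Pi))\ <\ n(\Pi)+c_p.$$
\end{theorem}

\begin{remark}
Some comments on the statement:
\begin{itemize}
\item The classical correspondence preserves depth: an irreducible complex representation of $G$ has a non-zero $K_n$-fixed vector exactly when its parameter is trivial on $\cG^u$ for $u>n-1$ (see \cite{BH}). Theorem~\ref{main} is the analogue in characteristic $p$. Irreducible objects now all have level $1$ and depth $0$, and both invariants are created by extensions. The constants depend neither on the length of $\Pi$ nor on $\F$, and no block is excluded.
\item We do not obtain an exact formula, and the constants are probably not optimal. For every $n$ there are examples of level $n$ and depth $n-1$ (Section~\ref{examples}).
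\item Since depth does not increase on passing to subquotients, any subquotient of a representation of level $n$ has level at most $n+c_p+1$. This is not formal, as taking $K_n$-invariants is not exact.
\end{itemize}
\end{remark}

Both parts are proved using the $(\varphi,\Gamma)$-module $D$ of $\Pi$ and its lattice $D^{++}$ of elements on which $\varphi$ is topologically nilpotent. For part (1), we use $D^{++}$ to cut out a finite-dimensional subspace of $\Pi$ which generates $\Pi$ up to finite codimension. This subspace is a relative of Hu's canonical diagram \cite{Hu}. The field of norms shows that it is fixed by a large group of upper triangular matrices, and a descending induction supplies the lower triangular ones.

For part (2), we first give a criterion on $D$ for $\cG^n$ to act trivially. Its proof uses the description of ramification groups by discs, as in \cite{AS}; the action of $\Gamma$ on Wach modules has been used to bound ramification in \cite{Cou}. The criterion shows that representations generated by Serre weights have depth less than $1$. A representation of level $n$ is built from $O(p^n)$ such layers. The main point is then that $\ell$ layers produce depth at most $\log_p\ell+O(1)$. For this we combine a normal form, like the one in Abrashkin's work on extensions of nilpotency class less than $p$ \cite{Abr}, with the inversion of $\gamma-1$ on the kernel of $\psi$, due to Cherbonnier and Colmez \cite{CC}.

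The distinction between ``peu'' and ``tr\`es ramifi\'ee'' was introduced by Serre \cite{Ser87} in order to predict where a representation $\bar\rho:G_\Q\to\GL_2(\F)$ first occurs among modular forms. Our first application concerns this question for deformations of $\bar\rho$. For simplicity we work in tame level $1$ and fix the determinant.

Let $\bar\rho$ be modular, absolutely irreducible and unramified outside $p$. Assume that $(\bar\rho|_{\cG})^{ss}$ is not a twist of $1\oplus 1$ or of $1\oplus\omega$. Let $\bT$ be the local component at $\bar\rho$ of the completed Hecke algebra of tame level $1$ over $W(\F)$, and let $\rho_\bT$ be the deformation of $\bar\rho$ that it carries. In many cases $\rho_\bT$ is the universal deformation unramified outside $p$ \cite{Boc}. For a finite quotient $A$ of $\bT/p$, put $\rho_A=\rho_\bT\otimes_\bT A$. We say that $\rho_A$ \emph{arises in level $p^n$} if $\bT\to A$ factors through the action of $\bT$ on $H^1(Y(p^n),\F)_{\bar\rho}$, where $Y(p^n)$ is the modular curve of level $K_n$.

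\begin{theorem}\label{global}
Suppose that $\det\rho_A=\det\bar\rho$, and let $d=d(\rho_A|_\cG)$. Then $\rho_A$ arises in level $p^n$ for $n=\lfloor d\rfloor+2$, and does not for $n<d-\frac{1}{p-1}$. So the least such $n$ is $\lfloor d\rfloor$, $\lfloor d\rfloor+1$ or $\lfloor d\rfloor+2$.
\end{theorem}

The lower bound on $n$ is a standard consequence of estimates going back to Fontaine \cite{Fon}. The new assertion is the upper bound, which is a level lowering theorem at $p$. Its proof uses Emerton's local-global compatibility theorem \cite{Eme}.

Our second application is to crystalline representations. Let $E/\Q_p$ be finite, let $k\geq 2$, and let $a_p$ lie in the maximal ideal of $\cO_E$. As is customary, we assume that $a_p^2\neq 4p^{k-1}$ and $a_p^2\neq(p+1)^2p^{k-2}$. Let $V_{k,a_p}$ be the crystalline representation with Hodge-Tate weights $(0,k-1)$ and parameter $a_p$, normalized as in \cite{BGR}. Write $Z$ for the center of $G$ and $T$ for the Hecke operator. The standard lattice $\Theta_{k,a_p}$ is the image of $\ind_{KZ}^G\Sym^{k-2}\cO_E^2$ in $\ind_{KZ}^G\Sym^{k-2}E^2/(T-a_p)$. Colmez's functor turns its completion into a lattice $\Lambda_{k,a_p}\subset V_{k,a_p}$. Let $\bar\Lambda_{k,a_p}$ be the reduction modulo the maximal ideal.

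\begin{theorem}\label{standard}
For all weights and all slopes, the following hold.
\begin{enumerate}
\item For every $m\geq 1$, we have $d(\Lambda_{k,a_p}/p^m)<4+\frac{p}{p-1}(m-1)$.
\item If a twist of $\bar\Lambda_{k,a_p}$ is an extension of $1$ by $1$, then that extension is unramified.
\item No twist of $\bar\Lambda_{k,a_p}$ is a ``tr\`es ramifi\'ee'' extension of $1$ by $\omega$.
\end{enumerate}
\end{theorem}

\begin{remark}
These statements compare with earlier work as follows.
\begin{itemize}
\item The bounds of \cite{CL} and \cite{Cou} apply to all lattices and in all dimensions, but grow like $\log_p k$. The bound in part (1) depends neither on $k$ nor on $E$.
\item In slope $1$, part (2) is proved at the end of \cite[\S7]{BGR}. Part (3) shows that the use of non-standard lattices in that paper cannot be avoided in any slope.
\item We do not compute $\bar V_{k,a_p}^{ss}$ itself in any new case.
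\end{itemize}
\end{remark}

The two parts of Theorem~\ref{main} are proved in Sections~\ref{sec1} and~\ref{sec2}. Theorems~\ref{global} and~\ref{standard} are proved in Sections~\ref{secglobal} and~\ref{secstandard}, and Section~\ref{examples} contains some examples.

\section{Basics}

Let $\chi:\cG\to\Gamma=\Z_p^\times$ be the cyclotomic character, let $\cH$ be its kernel, and put $\Gamma_n=1+p^n\Z_p$. Then $\chi(\cG^n)=\Gamma_n$ for $n\geq1$. For $u>0$, the group $\cG^u$ acts trivially on a finite module $V$ if and only if $u>d(V)$. Depth is unchanged by duality and by tame twists.

\subsection{$(\varphi,\Gamma)$-modules}\label{phigamma}

Let $\bE=\F_p((X))$ be the field of norms of the cyclotomic tower. The group $\cG$ acts on $\bE^{\rm sep}$, with $g(1+X)=(1+X)^{\chi(g)}$ and $\cH=\mathrm{Gal}(\bE^{\rm sep}/\bE)$. In this paper $v$ denotes the valuation of $\bE^{\rm sep}$ with $v(X)=1$.

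Let $V$ be a finite-dimensional representation of $\cG$ over $\F_p$; representations over $\F$ are viewed as such by restriction of scalars. Let $\bL/\bE$ be the finite extension cut out by $V|_\cH$, and let
$$D=D(V)=(\bL\otimes_{\F_p}V)^{\cH}.$$
Then $\bL\otimes_\bE D=\bL\otimes_{\F_p} V$. For $x\in D$, let $v(x)$ be the least valuation of a coordinate of $x$ in a basis of $V$. This function is discrete and $\Gamma$-invariant, and $v(\varphi x)=pv(x)$. Thus
$$D^{++}:=\{x : v(x)>0\}=\{x:\varphi^jx\to 0\}.$$
Each $x\in D$ has a unique expansion
\begin{equation}\label{expansion}
x=\sum_{b=0}^{p-1}(1+X)^b\varphi(x_b),\qquad x_b=\psi\big((1+X)^{-b}x\big),
\end{equation}
where $\psi$ is the usual left inverse of $\varphi$. It commutes with $\Gamma$.

\subsection{Ramification and the field of norms}

Write $\bL=k_\bL((\varpi))$. Let $J$ be the inertia group of $\bL/\bE$ and let $e=|J|$. For $r\geq 1/e$, put
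$$\Phi(r)=\sum_{\sigma\in J}\min\big(r,\,v(\sigma\varpi-\varpi)\big).$$
This function is strictly increasing and $\Phi(1/e)=1$. By \cite[IV, \S3, Lemme 3]{Ser68}, $\Phi(r)-1$ is the value at $er-1$ of the Herbrand function $\varphi_{\bL/\bE}$.

The field $\bL$ is the field of norms of a Galois extension $L_\infty/\Q_p$. Wintenberger \cite[\S3.3]{Win} shows that $\mathrm{Gal}(L_\infty/\Q_p)$ acts faithfully on $\bL$, and that its subgroup with upper index $u$ is its subgroup with lower index $\psi_{L_\infty/\Q_p}(u)$ for this action. Moreover $\psi_{L_\infty/\Q_p}=\psi_{\bL/\bE}\circ\psi_{\Q_p(\mu_{p^\infty})/\Q_p}$, and the last function takes the value $p^m-1$ at an integer $m\geq1$. So, for $g$ in the inertia subgroup of $\cG$,
\begin{equation}\label{wintenberger}
g \text{ acts on $\bL$ as an element of } \cG^m\iff \Phi\big(v(g\varpi-\varpi)\big)\geq p^m.
\end{equation}

\subsection{The functor $V$}\label{functor}

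Put $t=\matr p001$, $s=\matr 01p0$ and $u(b)=\matr 1b01$, and identify $\gamma\in\Gamma$ with $\matr{\gamma}001$. Let $x_0$ be the base vertex of the tree $G/KZ$. Removing the edge from $x_0$ to $sx_0$ leaves two half-trees $\cT^+$ and $\cT^-=s\cT^+$. The vertices of $\cT^+$ are the $u(b)t^jx_0$, for $b\in\Z_p$ and $j\geq0$.

Let $\Pi\in\mathrm{Rep}_\F(G)$. It is admissible, by \cite{BL} and \cite{Bre}. Choose a finite-dimensional $KZ$-stable subspace $W$ generating $\Pi$, and put
$$\Pi^{\pm}=\sum_{gx_0\in\cT^\pm}gW.$$
Then $\Pi=\Pi^++\Pi^-$ and $\Pi^-=s\Pi^+$. Another choice of $W$ changes $\Pi^+$ by a finite-dimensional space. Let $\Pi^\vee$ be the linear dual of $\Pi$, with its compact topology, and let $\F[[X]]$ act by $1+X=u(1)$. We use the following results from \cite[IV.1--IV.3]{Col}.
\begin{itemize}
\item The $\F[[X]]$-module $(\Pi^+)^\vee$ is finitely generated, and $D(\Pi)=(\Pi^+)^\vee[1/X]$ is an \'etale $(\varphi,\Gamma)$-module which is independent of $W$.
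\item The restriction map $\mathrm{res}:\Pi^\vee\to D(\Pi)$ is continuous, $\F[[X]]$-linear and $\Gamma$-equivariant, and $\mathrm{res}(t^{-1}\mu)=\psi(\mathrm{res}\,\mu)$.
\item $D(\Pi)$ is the $(\varphi,\Gamma)$-module of the Tate dual of $V(\Pi)$. The functor $V$ is covariant and exact.
\end{itemize}
In this setting \eqref{expansion} becomes
\begin{equation}\label{selfsimilar}
\mathrm{res}\,\mu=\sum_{b=0}^{p-1}(1+X)^b\,\varphi\big(\mathrm{res}(t^{-1}u(-b)\mu)\big),\qquad \mu\in\Pi^\vee.
\end{equation}

\subsection{Two lemmas}

\begin{lemma}\label{estimates}
Let $n\geq1$, and suppose that $\cG^n$ acts trivially on $V$. Then there is a number $c$, with $0<c<p^n$, such that for all $x\in D(V)$:
\begin{enumerate}
\item $v(\psi x)+c\geq (v(x)+c)/p$,
\item $v(\gamma x-x)\geq v(x)+p^m-c$, for all $m\geq n$ and $\gamma\in\Gamma_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta=\sum_{\sigma\neq1}v(\sigma\varpi-\varpi)=v(dX/d\varpi)$ be the valuation of the different of $\bL/\bE$, and put $c=\delta+1/e$.

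An element $\sigma\neq1$ of $J$ acts non-trivially on $V$, so $\Phi(v(\sigma\varpi-\varpi))<p^n$ by \eqref{wintenberger}. Hence, if $\Phi(r)\geq p^n$, then $r$ exceeds $1/e$ and all these $v(\sigma\varpi-\varpi)$, and so $\Phi(r)=r+\delta$. Taking $\Phi(r)=p^n$ gives $c<p^n$.

Lift $\gamma\in\Gamma_m$ to $g\in\cG^m$. By \eqref{wintenberger} and the previous paragraph, $v(g\varpi/\varpi-1)\geq p^m-c$. As $g$ fixes $k_\bL$, we get $v(gy-y)\geq v(y)+p^m-c$ for all $y\in\bL$. Since $g$ acts on $\bL\otimes V$ as $g\otimes1$, this proves (2).

The operator $\psi$ also acts coordinate by coordinate. On $\bL$ it is given by the Cartier operator, which sends $y\,dX/(1+X)$ to $\psi(y)\,dX/(1+X)$. Write $y\,dX/(1+X)=h\,d\varpi/\varpi$, so that $v(h)=v(y)+c$. The Cartier operator replaces $h=\sum h_i\varpi^i$ by $\sum h_{pi}^{1/p}\varpi^i$, whose valuation is at least $v(h)/p$. This proves (1).
\end{proof}

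\begin{lemma}\label{layer}
Let $d\geq0$, and let $L/\Q_p$ be a finite Galois extension fixed by $\cG^u$ for all $u>d$. Let $V$ be a finite $\cG$-module. Suppose that $G_L$ acts on $V$ through an elementary abelian $p$-group, or that $V|_{G_L}$ is a subquotient of the $p$-torsion of a semistable abelian variety over $L$. Then $d(V)\leq d+\frac p{p-1}$.
\end{lemma}

\begin{proof}
Let $e_L$ be the ramification index of $L$. The group $G_L^y$ acts trivially on $V$ for $y>pe_L/(p-1)$. In the first case this is class field theory, because units of such a level are $p$-th powers. In the second case it is the semistable form of Fontaine's bound \cite[Thm.~1.1]{Hat}. For $u>d$ we have $\cG^u=G_L^{y}$ with $y=\psi_{L/\Q_p}(u)\geq e_L(u-d)$, and the lemma follows.
\end{proof}

\section{From depth to level}\label{sec1}

Let $\Pi\in\mathrm{Rep}_\F(G)$ and $D=D(\Pi)$. We may assume that $D\neq0$, since otherwise $\Pi$ is finite-dimensional. The subspace $\mathrm{res}^{-1}(D^{++})$ of $\Pi^\vee$ is open. Let $W^\flat\subset\Pi$ be its annihilator, which is finite-dimensional. Part (1) of Theorem~\ref{main} follows from the next two propositions.

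\begin{prop}
The subrepresentation of $\Pi$ generated by $W^\flat$ has finite codimension.
\end{prop}

\begin{proof}
Let $N\subset\Pi^\vee$ be the annihilator of this subrepresentation. It is $G$-stable and $\mathrm{res}(N)\subset D^{++}$. So the infimum $\beta$ of $v$ on $\mathrm{res}(N)$ is positive. By \eqref{selfsimilar} we have $\beta\geq p\beta$, and hence $\mathrm{res}(N)=0$.

Thus the image of $N$ in $(\Pi^+)^\vee$ lies in the torsion submodule, which is finite. Applying $s$, we see that the image of $N$ in $(\Pi^-)^\vee$ is finite too. As $\Pi=\Pi^++\Pi^-$, the space $N$ is finite.
\end{proof}

\begin{prop}
If $n\geq1$ and $\cG^n$ acts trivially on $V(\Pi)$, then $K_{n+1}$ fixes $W^\flat$ pointwise.
\end{prop}

\begin{proof}
Let $c<p^n$ be the constant of Lemma~\ref{estimates} for $D$, and let $\beta$ be the minimum of $v$ on the lattice $\mathrm{res}(\Pi^\vee)$. Since $\mathrm{res}\,\mu=\psi(\mathrm{res}(t\mu))$, part (1) of the lemma gives $\beta+c\geq(\beta+c)/p$. So $\beta\geq-c$.

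The pointwise stabilizer of $W^\flat$ is the open subgroup
$$\Sigma=\{g\in G:\mathrm{res}(g\mu)-\mathrm{res}(\mu)\in D^{++}\text{ for all }\mu\in\Pi^\vee\}.$$
It contains $u(b)$ for $b\in p^n\Z_p$, because $v((1+X)^b-1)\geq p^n>c$. It contains $\Gamma_{n+1}$ by part (2) of the lemma, because $p^{n+1}>2c$. It contains $Z\cap K_1$, on which the central character is trivial.

We have $K_j\subset\Sigma$ for large $j$. So it suffices to show that, for $j\geq n+1$, if $K_{j+1}\subset\Sigma$ then $K_j\subset\Sigma$. The group
$$t^{-1}K_jt=\begin{pmatrix}1+p^j\Z_p&p^{j-1}\Z_p\\ p^{j+1}\Z_p&1+p^j\Z_p\end{pmatrix}$$
is the product of its lower unipotent, diagonal and upper unipotent subgroups. The first lies in $K_{j+1}$, and we have just seen that the other two lie in $\Sigma$. Hence $t^{-1}K_jt\subset\Sigma$.

Now let $g\in K_j$. As $K_j$ is normal in $K$, we can write $t^{-1}u(-b)g=g_b\,t^{-1}u(-b)$ with $g_b\in t^{-1}K_jt$. Put $\mu_b=t^{-1}u(-b)\mu$. Then \eqref{selfsimilar} gives
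$$\mathrm{res}(g\mu)-\mathrm{res}(\mu)=\sum_{b=0}^{p-1}(1+X)^b\varphi\big(\mathrm{res}(g_b\mu_b)-\mathrm{res}(\mu_b)\big)\in D^{++}.$$
So $g\in\Sigma$.
\end{proof}

\section{From level to depth}\label{sec2}

\subsection{A criterion for bounded ramification}

\begin{prop}\label{criterion}
Let $D=D(V)$ and $n\geq1$. Suppose that there is a $\psi$-stable $\F_p[[X]]$-lattice $M\subset D$ such that $(\gamma-1)M\subset D^{++}$ for all $\gamma\in\Gamma_n$. Then $\cG^n$ acts trivially on $V$.
\end{prop}

\begin{proof}
For $z\in M$, the components $z_b$ in \eqref{expansion} lie in $M$. Consider the polynomial
$$B_z(Y)=\sum_{b=0}^{p-1}\big((1+Y)^b-1\big)(1+X)^b\varphi(z_b)\in D[Y],$$
which has degree less than $p$. For $0\leq a\leq p-1$, put $\gamma=1+ap^n$ and $Y_a=(1+X)^{ap^n}-1$. Then
$$\gamma z-z=B_z(Y_a)+\sum_b(1+X)^{b\gamma}\varphi(\gamma z_b-z_b),$$
so $B_z(Y_a)\in D^{++}$. Since $Y_a/X^{p^n}\equiv a\bmod X$, the Vandermonde determinant of these $p$ quotients is a unit. Therefore
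\begin{equation}\label{small}
B_z(X^{p^n}Y)\in D^{++}[Y].
\end{equation}

Fix $g\in\cG^n$ and put $\eta=g\varpi-\varpi$. By \eqref{wintenberger} we have $\Phi(v(\eta))\geq p^n$, and in particular $v(\eta)>v(\varpi)$. So the substitution $\varpi\mapsto\varpi+\eta S$ defines a ring homomorphism $y\mapsto\tilde y$ from $\bL=k_\bL((\varpi))$ to the Tate algebra $\bL\langle S\rangle$. We have $\tilde y(0)=y$ and $\tilde y(1)=gy$.

Write $X=F(\varpi)$, where $F$ is a power series over $k_\bL$. The series $F-X$ over $\cO_\bL$ has Weierstrass degree $e$, and its roots are the $\sigma\varpi$ for $\sigma\in J$. Hence $\tilde X-X$ is the product of $\prod_{\sigma\in J}(\varpi-\sigma\varpi+\eta S)$ with a unit of $\cO_\bL\langle S\rangle$. Its Gauss valuation is therefore $\Phi(v(\eta))\geq p^n$. So
$$1+\tilde X=(1+X)(1+Y'),\qquad Y'\in X^{p^n}\cO_\bL\langle S\rangle.$$

A linear form $\lambda:V\to\F_p$ induces an $\bE$-linear map $\lambda:D\to\bL$ with $\lambda(\varphi z)=\lambda(z)^p$. For $z\in M$, let $f_z=\widetilde{\lambda(z)}-\lambda(z)$, a series in $S$ without constant term. From $\lambda(z)=\sum_b(1+X)^b\lambda(z_b)^p$ we obtain
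$$f_z=\lambda(B_z)(Y')+\sum_b(1+\tilde X)^bf_{z_b}^{\,p}.$$
All the coefficients of the first term have positive valuation, by \eqref{small}. The coefficient of $S^j$ in the second term involves only coefficients of the $f_{z_b}$ of degree at most $j/p$. By induction on $j$, all the coefficients of all the $f_z$ have positive valuation. Setting $S=1$ gives
$$v\big(g(\lambda(z))-\lambda(z)\big)>0\qquad\text{for all }z\in M.$$

Now $g(\lambda(z))=(g\lambda)(\chi(g)z)$, where $g\lambda=\lambda\circ g^{-1}$, and $\chi(g)z-z\in D^{++}$. So the form $\lambda'=g\lambda-\lambda$ has positive valuation on $M$. By \eqref{expansion}, the infimum $\beta>0$ of $v$ on $\lambda'(M)$ satisfies $\beta\geq p\beta$. Hence $\lambda'(M)=0$, and so $\lambda'=0$. As $\lambda$ was arbitrary, $g$ acts trivially on $V$.
\end{proof}

\subsection{The case of Serre weights}

\begin{prop}\label{weights}
If $\Pi\in\mathrm{Rep}_\F(G)$ is generated by a semisimple representation of $K$, then $\cG^1$ acts trivially on $V(\Pi)$.
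\end{prop}

\begin{proof}
Let $\sigma$ be an irreducible $KZ$-submodule of $\Pi$. By \cite{BL}, the endomorphism ring of $\ind_{KZ}^G\sigma$ is $\F[T]$, where $T$ sends a function supported at a vertex to one supported on its neighbours. For $f\neq0$, the quotient $\ind_{KZ}^G\sigma/f(T)$ has finite length, by \cite{BL} and \cite{Bre}. As $\Hom_{KZ}(\sigma,\Pi)$ is finite-dimensional, $\Pi$ is a quotient of a finite sum of representations of this form. Since $V$ is exact, we may assume that
$$\Pi=\ind_{KZ}^G\sigma/f(T)=\ind_{KZ}^G(\sigma\otimes A)/(T-a),\qquad A=\F[a]/f(a).$$
Take $W$ to be the image of $\sigma\otimes A$. It is fixed by $K_1$.

We claim that $\Pi^+\cap\Pi^-\subset W+sW$. An element of the intersection is represented by functions $F^+$ and $F^-$ with $F^+-F^-=(T-a)(h^++h^-)$, where $F^\pm$ and $h^\pm$ are supported on $\cT^\pm$. It is then also represented by
$$F^+-(T-a)h^+=F^-+(T-a)h^-.$$
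The left side is supported on $\cT^+\cup\{sx_0\}$ and the right side on $\cT^-\cup\{x_0\}$, which proves the claim. In particular $\Gamma_1$ acts trivially on $\Pi^+\cap\Pi^-$.

Let $\gamma\in\Gamma_1$ and $\mu\in\Pi^\vee$. Then $(\gamma-1)\mu$ vanishes on $\Pi^+\cap\Pi^-$. So there is $\nu\in\Pi^\vee$ which agrees with $(\gamma-1)\mu$ on $\Pi^+$ and vanishes on $\Pi^-$. For $1\leq b\leq p-1$ we have $u(b/p)\Pi^+\subset\Pi^-$, so \eqref{selfsimilar} gives $\mathrm{res}(t\nu)=\varphi(\mathrm{res}\,\nu)$. The spaces $t^j\Pi^-$ increase with $j$ and exhaust $\Pi$. Hence we may iterate, and $\varphi^j(\mathrm{res}\,\nu)=\mathrm{res}(t^j\nu)\to0$.

This shows that $(\gamma-1)\mathrm{res}\,\mu\in D^{++}$. Now apply Proposition~\ref{criterion} to $M=\mathrm{res}(\Pi^\vee)$.
\end{proof}

\subsection{Successive extensions}

\begin{prop}\label{growth}
Let $V$ be a finite-dimensional representation of $\cG$ over $\F_p$, with a $\cG$-stable filtration $0=V_0\subset\dots\subset V_\ell=V$ such that $\cG^1$ acts trivially on each $V_j/V_{j-1}$. If $m$ is an integer with $(p-1)p^{m-3}\geq4\ell$, then $\cG^m$ acts trivially on $V$.
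\end{prop}

Throughout this subsection $\gamma=1+p^2$. If $\cG^1$ acts trivially on a representation $U$, then Lemma~\ref{estimates} holds with some $c<p$. So for non-zero $x\in D(U)$ we have
\begin{equation}\label{depthone}
v(\psi x)+p\geq\frac{v(x)+p}{p},\qquad v(\gamma x-x)>v(x)+p^2-p,
\end{equation}
and $v(\psi^jx)\geq-p$ for all large $j$.

\begin{lemma}\label{inverse}
Suppose that $\cG^1$ acts trivially on $U$. Let $h\geq p$, and let $x,y\in D(U)$ satisfy
$$v(\psi x)\geq-p\quad\text{and}\quad v\big((\gamma-1)x+(1-\varphi)y\big)\geq-h.$$
Then $v(x)$ and $v(\varphi y)$ are at least $-h+p-2p^2$.
\end{lemma}

\begin{proof}
Put $R=(\gamma-1)x+(1-\varphi)y$ and $h'=p+(h-p)/p$, so that $p\leq h'\leq h$. By \eqref{depthone}, $\psi$ takes elements of valuation at least $-h$ to elements of valuation at least $-h'$. Therefore
$$(\psi-1)y=\psi R-(\gamma-1)\psi x$$
has valuation at least $-h'$. If $v(y)<-h'$, then \eqref{depthone} gives $v(\psi y)>v(y)$, a contradiction. So $v(y)\geq-h'$ and $v(\varphi y)\geq-ph'=-h+p-p^2$.

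For $1\leq b\leq p-1$, take the $b$-th component \eqref{expansion} of the identity $(\gamma-1)x=R-y+\varphi y$. We get
$$\big((1+X)^{bp}-1\big)\gamma x_b+(\gamma-1)x_b=(R-y)_b.$$
If $x_b\neq0$, the first term on the left has valuation $v(x_b)+p$, and by \eqref{depthone} the second has larger valuation. The right side has valuation at least $-h'$. So $v(x_b)\geq-h'-p$. The same bound holds for $x_0=\psi x$. Hence $v(x)\geq-ph'-p^2=-h+p-2p^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{growth}]
Let $\bar V_j=V_j/V_{j-1}$ and $\bar D=\bigoplus_jD(\bar V_j)$. Choose an $\bE$-linear splitting of the filtration on $D=D(V)$, and use it to identify $D$ with $\bar D$. We write $\varphi$, $\psi$, $\gamma$ for the operators of $\bar D$ and of $\mathrm{End}_\bE(\bar D)$. Those of $D$ are then
$$\varphi_D=P\circ\varphi,\qquad\psi_D=\psi\circ P^{-1},\qquad\gamma_D=Q\circ\gamma,$$
where $P=1+\sum_{i\geq1}P_i$ and $Q=1+\sum_{i\geq1}Q_i$, with
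$$P_i,\ Q_i\in D(U_i),\qquad U_i=\bigoplus_j\Hom(\bar V_{j+i},\bar V_j).$$
The group $\cG^1$ acts trivially on each $U_i$. The valuation of a product of endomorphisms is at least the sum of their valuations.

We first normalize the splitting. Changing it by $1+C$, for $C\in D(U_i)$, leaves $P_1,\dots,P_{i-1}$ unchanged and adds $(\varphi-1)C$ to $P_i$. With $C=-\sum_{j=1}^N\psi^jP_i$, this replaces $\psi P_i$ by $\psi^{N+1}P_i$. Taking $N$ large, for $i=1,2,\dots$ in turn, we may assume that $v(\psi P_i)\geq-p$ for all $i$.

Since $\varphi_D$ and $\gamma_D$ commute, we have $P\varphi(Q)=Q\gamma(P)$. In degree $i$ this reads
\begin{equation}\label{commute}
(\gamma-1)P_i+(1-\varphi)Q_i=\sum_{0<j<i}\big(P_j\varphi(Q_{i-j})-Q_j\gamma(P_{i-j})\big).
\end{equation}
We claim that
\begin{equation}\label{linear}
v(P_i),\ v(\varphi Q_i),\ v(Q_i)\ \geq\ -(4i-2)p^2.
\end{equation}
The bound for $Q_i$ follows from that for $\varphi Q_i$. For $i=1$ the right side of \eqref{commute} is zero, and we apply Lemma~\ref{inverse} with $h=p$. For $i>1$ it has valuation at least $-(4i-4)p^2$, by induction, and we apply the lemma with $h=(4i-4)p^2$. This proves the claim.

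For $x=(x^{(j)})_j\in\bar D$, define
$$w(x)=\min_j\big(v(x^{(j)})+4p^2(\ell-j)\big).$$
By \eqref{linear}, both $P-1$ and $Q-1$ increase $w$ by at least $2p^2$. In particular $P$ and $Q$ preserve $w$. We deduce three facts.
\begin{enumerate}
\item[(a)] The lattice $M=\{x:w(x)\geq-p\}$ is stable under $\psi_D$ and $\gamma_D$. This follows from the first inequality in \eqref{depthone}.
\item[(b)] If $w(x)=4p^2(\ell-1)+\epsilon$ with $\epsilon>0$, then $x\in D^{++}$. Indeed, every $v(x^{(j)})$ is at least $\epsilon$, so $w(\varphi_Dx)\geq w(x)+(p-1)\epsilon$. Iterating, we find that $\varphi_D^Nx\to0$.
\item[(c)] The operator $\gamma_D-1=(Q-1)\gamma+(\gamma-1)$ increases $w$ by more than $p^2-p$. This follows from the second inequality in \eqref{depthone}.
\end{enumerate}
The hypothesis forces $m\geq3$. As we are in characteristic $p$, fact (c) shows that $\gamma_D^{p^{m-2}}-1=(\gamma_D-1)^{p^{m-2}}$ increases $w$ by more than $(p-1)p^{m-1}\geq4p^2\ell$. By (b), it takes $M$ into $D^{++}$. The element $\gamma^{p^{m-2}}$ generates $\Gamma_m$ topologically, so $(\gamma'-1)M\subset D^{++}$ for every $\gamma'\in\Gamma_m$. We conclude by Proposition~\ref{criterion}.
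\end{proof}

\subsection{Conclusion}

\begin{cor}\label{loewy}
Let $\Pi\in\mathrm{Rep}_\F(G)$ be generated by a $K$-stable subspace of Loewy length at most $\ell$. If $(p-1)p^{m-3}\geq4\ell$, then $\cG^m$ acts trivially on $V(\Pi)$.
\end{cor}

\begin{proof}
The socle filtration of the subspace generates a filtration of $\Pi$ of length at most $\ell$. Proposition~\ref{weights} applies to each graded piece. Now use the exactness of $V$ and Proposition~\ref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (2)]
We may replace $\Pi$ by the subrepresentation generated by $\Pi^{K_n}$, as this does not change $V(\Pi)$.

The group $K_1/(Z\cap K_1)$ is uniform of dimension $3$. So the graded ring of its completed group algebra over $\F$ is the polynomial ring on the classes of $g_i-1$, for three generators $g_i$ \cite[Thm.~7.24]{DDMS}. The elements $(g_i-1)^{p^{n-1}}$ kill $\Pi^{K_n}$. Hence so does the $3p^{n-1}$-th power of the augmentation ideal.

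Thus $\Pi^{K_n}$ has a filtration of length at most $3p^{n-1}$ whose graded pieces are representations of $\GL_2(\F_p)$. Each of these has Loewy length at most $3$: see \cite[\S7]{Alp} for $\mathrm{SL}_2(\F_p)$, which is a normal subgroup of index prime to $p$. So Corollary~\ref{loewy} applies with $\ell=9p^{n-1}$. Its hypothesis becomes $(p-1)p^{m-n-2}\geq36$, which holds for $m=n+c_p$.
\end{proof}

The final inequalities in Theorem~\ref{main} follow from part (2), and from part (1) applied with $n=\lfloor d(V(\Pi))\rfloor+1$.

\section{Level lowering at $p$}\label{secglobal}

We keep the hypotheses of Theorem~\ref{global}, and write $A=\bT/\mathfrak a$. Let $H_n=H^1(Y(p^n),\F)_{\bar\rho}$ and $H=\varinjlim H_n$. Since $\bar\rho$ is absolutely irreducible, $H^{K_n}=H_n$.

We need the following consequence of \cite[Thm.~6.2.13]{Eme}. There is an isomorphism of $A[G_\Q\times G]$-modules
$$H[\mathfrak a]\cong\rho_A\otimes_A\pi_A\otimes_A\Hom_\F(A,\F).$$
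Here $\pi_A$ is a smooth $A[G]$-module of finite length, and $V(\pi_A)$ is $\rho_A|_\cG$, up to a twist by a power of $\omega$ which depends on normalizations. The central character of $\pi_A$ is given by $\det\rho_A$, again up to a power of $\omega$.

\begin{proof}[Proof of Theorem~\ref{global}]
Let $\Pi=H[\mathfrak a]$. It lies in $\mathrm{Rep}_\F(G)$, because $\det\rho_A=\det\bar\rho$. Up to a tame twist, $V(\Pi)$ is the sum of two copies of $\rho_A|_\cG\otimes_A\Hom_\F(A,\F)$. So it has depth $d$ and is a faithful $A$-module.

Let $n=\lfloor d\rfloor+2$, and let $\Pi'$ be generated by $\Pi^{K_n}\subset H_n$. By Theorem~\ref{main} (1), $V(\Pi')=V(\Pi)$. An element of $\bT$ which kills $H_n$ kills $\Pi'$, since $\bT$ commutes with $G$. It therefore kills $V(\Pi)$, and so lies in $\mathfrak a$. Thus $\rho_A$ arises in level $p^n$.

Conversely, suppose that $\rho_A$ arises in level $p^n$, for some $n\geq1$. By \cite{Car94}, $H_n$ is of the form $\rho_\bT\otimes_\bT M$, for some $\bT$-module $M$. So an element of $\cG$ which acts trivially on $H_n$ also acts trivially on $\rho_A$, and $d\leq d(H_n)$.

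Now $H_n$ is a direct summand of the dual of the $p$-torsion of the Jacobian of $X(p^n)$. The components at $p$ of the automorphic representations occurring in this Jacobian have $K_n$-fixed vectors. Their parameters are thus trivial on $\cG^u$ for $u>n-1$. By \cite{Car86} and Grothendieck's criterion, the Jacobian becomes semistable over a finite Galois extension of $\Q_p(\mu_p)$ which is Galois over $\Q_p$ and fixed by these groups. Lemma~\ref{layer} gives $d\leq n-1+\frac p{p-1}=n+\frac1{p-1}$.
\end{proof}

\section{The standard lattice}\label{secstandard}

Write $\Theta=\Theta_{k,a_p}$ and $\Lambda=\Lambda_{k,a_p}$, and let $\F$ be the residue field of $E$, which we are free to enlarge. By \cite{BB}, \cite{Ber} and \cite{Col}, as recalled in \cite[\S\S2.2, 7.2]{BGR}, each $\Theta/p^m$ has finite length and $V(\Theta/p^m)=\Lambda/p^m$. Moreover $V(\bar\Theta)=\bar\Lambda$, and $\bar\Theta^{ss}$ corresponds to $\bar\Lambda^{ss}$ under the semisimple mod $p$ correspondence.

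The only other property of $\Theta$ that we use is that $K_1$ acts trivially on $\Sym^{k-2}(\cO_E/p)^2$, whatever the value of $k$. Thus $\Theta/p$ and $\bar\Theta$ are generated by their $K_1$-invariants.

\subsection{The ramification bound}

\begin{proof}[Proof of Theorem~\ref{standard} (1)]
The ring $\cO_E/p$ is an $\F$-algebra, and $\Theta/p$ lies in $\mathrm{Rep}_\F(G)$. It is generated by a representation of $\GL_2(\F_p)$, so Corollary~\ref{loewy} applies with $\ell=3$. As $(p-1)p\geq12$, we get $d(\Lambda/p)<4$.

The kernel of the action of $\cG$ on $\Lambda/p^m$ acts on $\Lambda/p^{m+1}$ through an elementary abelian $p$-group. The result now follows from Lemma~\ref{layer}, by induction on $m$.
\end{proof}

\subsection{Extensions of $1$ by $1$}

\begin{proof}[Proof of Theorem~\ref{standard} (2)]
Here $\bar\Theta$ is an extension of an irreducible principal series $\pi=\mathrm{Ind}_B^G\xi$ by itself, where $B$ is the Borel subgroup. The space of self-extensions of $\pi$ with a central character has dimension $2$ \cite[\S9]{Pas}. It therefore consists of the representations $\mathrm{Ind}_B^G\tilde\xi$, where $\tilde\xi$ runs over the self-extensions of the character $\xi$ of the torus on which $Z$ acts by scalars.

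A $K_1$-invariant function in $\mathrm{Ind}_B^G\tilde\xi$ maps $K$ into the subspace of $\tilde\xi$ fixed by $B\cap K_1$. Since these functions generate $\bar\Theta$, that subspace is all of $\tilde\xi$. So $\tilde\xi$ splits over $B\cap K$, and the extension $\bar\Theta$ splits over $K$. Hence $\bar\Theta$ is generated by its $K$-socle.

By Proposition~\ref{weights}, $\cG^1$ acts trivially on $\bar\Lambda$. By class field theory, a homomorphism $\cG\to\F$ which is trivial on $\cG^1$ is unramified.
\end{proof}

\subsection{Extensions of $1$ by $\omega$}\label{tres}

Let $\St$ be the Steinberg representation, and let $\pi$ be the principal series denoted $\pi(p-3,1,\omega)$ in \cite{BGR}. Then $V(\St)=\omega$ and $V(\pi)=1$. We use two facts from \cite[VII.4]{Col} and \cite[\S7.3]{BGR}.
\begin{enumerate}
\item[(a)] Every extension of $\pi$ by $\St$ splits.
\item[(b)] Let $\Pi$ be a non-split extension of $\pi$ by $\mathcal E$, where $\mathcal E$ is a non-split extension of $1$ by $\St$. If $\mathcal E$ is generated by a $K$-fixed vector, then $V(\Pi)$ is ``peu ramifi\'ee''.
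\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{standard} (3)]
Suppose that a twist $\Pi$ of $\bar\Theta$ has $V(\Pi)$ ``tr\`es ramifi\'ee''. Then $V(\Pi)$ is non-split and has depth $\frac p{p-1}>1$. The Jordan-H\"older factors of $\Pi$ are $\St$, $1$ and $\pi$.

As $V(\Pi)$ is non-split, $\pi$ cannot come before $\St$ in a composition series. By (a), it cannot come immediately after $\St$ either. So $\Pi$ is uniserial, and its non-zero subrepresentations are $\St\subset\mathcal E\subset\Pi$, with $\mathcal E/\St=1$.

The group $K_1$ is generated by its stabilizers of points of $\mathbb P^1(\Q_p)$. So a function on $\mathbb P^1(\Q_p)$ which is $K_1$-invariant modulo constants is $K_1$-invariant. Hence $\St^{K_1}$ is the Steinberg representation of $\GL_2(\F_p)$, which is injective. We can thus write $\Pi^{K_1}=\St^{K_1}\oplus W'$. Here $W'\neq0$, since $\Pi^{K_1}$ generates $\Pi$.

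An irreducible $K$-submodule $\sigma\subset W'$ is not contained in $\St$, so it generates either $\mathcal E$ or $\Pi$. In the first case $\sigma$ embeds in $\mathcal E/\St$ and so is trivial, contradicting (b). In the second case Proposition~\ref{weights} gives $d(V(\Pi))<1$, which is again a contradiction.
\end{proof}

\section{Examples}\label{examples}

We first show that both invariants in Theorem~\ref{main} are unbounded. Let $A=\F[\Gamma_1/\Gamma_n]$, and let $\xi:\Q_p^\times\to A^\times$ be the character which is tautological on $\Gamma_1$, trivial on roots of unity, and has $\xi(p)=2$. Put $\Pi=\mathrm{Ind}_B^G(\xi\otimes\xi^{-1})$. Its reduction modulo the maximal ideal of $A$ is irreducible, so $\Pi^{K_n}$ generates $\Pi$ by Nakayama's lemma. For $m<n$, a $K_m$-invariant function takes its values in the proper ideal $A^{\Gamma_m}$. So $n(\Pi)=n$. On the other side, $V(\Pi)$ is a tame twist of $\xi^{\pm1}$, and has depth $n-1$.

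Next, let $\Pi$ be one of Colmez's uniserial representations of length $3$ with $V(\Pi)$ ``tr\`es ramifi\'ee''. Its depth is $1+\frac1{p-1}$. The argument of Section~\ref{tres} shows that $n(\Pi)\geq2$, and Theorem~\ref{main} shows that $n(\Pi)\leq3$.

The bound in Theorem~\ref{standard} (1) does not hold for arbitrary representations of small dimension. A character of $\Gamma_1$ of order $p^j$, with values in $\cO_E^\times$ for $E=\Q_p(\mu_{p^j})$, still has order $p^j$ modulo $p$. Its reduction modulo $p$ therefore has depth $j$.

Finally, take $p=5$ and the cusp form $\Delta$, so that $k=12$ and $a_p=4830$. It is shown in \cite[\S8]{BGR} that the lattice whose reduction is a non-split extension of $\omega$ by $\omega^2$ has ``tr\`es ramifi\'ee'' reduction. By Theorem~\ref{standard} (3), this lattice is not the standard one. So $\bar\Lambda_{12,4830}$ contains $\omega$ as a subrepresentation.

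\end{document}
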